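# On the long-time convergence of PINNs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Physics-informed neural networks (PINNs) are expected to make predictions where no data have been collected. We prove that they do so for nonlinear parabolic systems on the torus, including the Navier–Stokes equations, and we compute their risk exactly. Noisy point measurements arrive at rate $n$ in an arbitrarily small region. After a time of order $\log n$, the squared error of the PINN on the whole domain is $O(1/n+\delta^2)$, where $\delta$ is the modeling error. This bound is uniform in time, even for chaotic solutions. When the physical penalty is large, the forecasting risk is asymptotic to $2\sigma^2\Lambda/n$, where $\sigma^2$ is the noise variance and $\Lambda$ is the sum of the positive Lyapunov exponents. No estimator that tolerates a small modeling error has a better constant. An oracle that knows the exact law of the solution has risk $2\sigma^2h/n$, where $h$ is the Kolmogorov–Sinai entropy. The PINN therefore matches this oracle if and only if Pesin's formula $h=\Lambda$ holds.

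## 1 Introduction

**Physics-informed machine learning.** A PINN (Raissi et al., 2019) is fitted to measurements while being penalized for violating a partial differential equation (PDE). A central argument for the method is that the equation carries information to places and times at which nothing was measured (Karniadakis et al., 2021).

Doumèche, Biau, and Boyer (2023) proved that Sobolev-regularized PINNs converge strongly for linear systems on a fixed domain. With $N$ observations, their squared error on the support of the data is of order $N^{-1/2}$, up to logarithms. Their work leaves three questions open: what happens for nonlinear systems, how large the error is away from the data, and by how much the physics speeds up learning. We answer all three for nonlinear parabolic systems observed over long times.

**Vocabulary and use cases.** Think of a fluid monitored by a few noisy sensors in a small part of the domain. *Reconstruction* is the estimation of the past flow at the sensors. *Extrapolation* is its estimation elsewhere. *Forecasting* is the estimation of the current state from past data, which amounts to predicting the next measurement.

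The difficulty is the time horizon $T$. Error bounds based on Grönwall's lemma contain a factor $e^{CT}$ (see De Ryck and Mishra, 2024), and in chaotic systems errors do grow exponentially.

**Related work and contributions.** For linear PDEs on a fixed domain, the gain due to the physics has been studied by Doumèche et al. (2024), Doumèche (2026), and Brogat-Motte et al. (2026). Mishra and Molinaro (2022) bound the extrapolation error of PINNs for linear equations, in terms of the training error.

For the two-dimensional Navier–Stokes equations, Nickl and Titi (2024) prove posterior consistency, and Konen and Nickl (2025) obtain parametric rates. Both use a fixed horizon and measurements spread over the whole domain. Bounds that are uniform in time are known for filters whose observations resolve the whole domain (Azouani et al., 2014; Sanz-Alonso and Stuart, 2015). Biswas et al. (2021) use local noiseless observations and reach a prescribed accuracy.

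We obtain a parametric rate, uniformly in time, from local and noisy data and with an imperfect model. We then find the exact constant and prove that it is optimal. We are not aware of an earlier result of either kind for a nonlinear PDE.

Several ingredients are borrowed. In function space, the estimator is a version of the minimum-energy estimator of Mortensen (1968). Its stability proof is related to full information estimation (Allan and Rawlings, 2021), and uses a compactness–uniqueness argument and the hole-filling iteration of Widman (1971). For linear systems, the link between filtering or control performance and unstable growth rates is classical (Iglesias, 2001; Mitter and Newton, 2005). So is the link between estimation error and information (Duncan, 1970; Guo et al., 2005).

**Overview.** Section 2 defines the estimator. Section 3 proves its strong convergence on the whole domain, uniformly in time (Theorem 3.3). Section 4 computes its risk (Theorem 4.1). Section 5 compares it with all other estimators, for imperfect models (Theorem 5.1) and for perfect models (Theorem 5.2). The proofs are in the Appendix.

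## 2 The PINN framework

**Notation.** Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^d$, and fix integers $k\geqslant1$ and $m>d/2$. Functions take values in $\mathbb R^{d_2}$. Let $A=I+\Upsilon(-\Delta)^k$, where $\Upsilon$ is a diagonal matrix with positive entries. Let $\Pi$ be a Fourier multiplier that is an orthogonal projection and commutes with $A$, such as the identity or the Leray projector. Set
$$H=\Pi H^m(\mathbb T),\qquad V=\Pi H^{m+k}(\mathbb T),\qquad \|u\|_V=\|A^{1/2}u\|_H .$$
For an interval $J$, let $X(J)=H^1(J;H)\cap L^2(J;D(A))$. This Hilbert space embeds in $C(J;V)$. For a probability measure $\mu$ on $\mathbb T$, we write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$.

**The PDE system.** The physical model is $\mathscr F(u)=0$, where
$$\mathscr F(u)=\partial_tu+Au-\mathcal P(u),\qquad \mathcal P(u)=\Pi\,P\big(x,(\partial^\alpha u)_{|\alpha|\leqslant k}\big),$$
and $P$ is any polynomial whose coefficients are real analytic in $x$. Since $H^m$ is an algebra, $\mathcal P:V\to H$ is a continuous polynomial. The linearization of $\mathscr F$ at $v$ is $L_v=\partial_t+A-\mathcal P'(v)$.

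*Example 2.1 (Navier–Stokes equations).* Take $k=1$, $\Upsilon$ equal to the viscosity, $\Pi$ the Leray projector, and $\mathcal P(u)=\Pi(u-u\cdot\nabla u+f)$ with $f$ analytic. Polynomial reaction–diffusion systems also have $k=1$. The Kuramoto–Sivashinsky and Cahn–Hilliard equations have $k=2$.

**Hybrid modeling.** Fix $M>1$. A function $u\in X(J)$ is *admissible* if $\sup_J\|u(t)\|_V\leqslant M$. This constraint is our Sobolev regularization. We assume that the unknown function $u^\star$ is admissible. For the three-dimensional Navier–Stokes equations, this is a regularity assumption on the observed flow. The function $u^\star$ need not solve the PDE, and its modeling error is
$$\delta(u^\star)^2=\sup_s\int_s^{s+1}\|\mathscr F(u^\star)\|_H^2\,dt .$$

The measurement times $t_i$ form a Poisson process of rate $n\in\mathbb N^\star$, so $n$ is the mean number of observations per unit time. We observe $(t_i,\mathbf X_i,Y_i)$, where
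$$Y_i=u^\star(t_i,\mathbf X_i)+\varepsilon_i,\qquad \mathbf X_i\sim\mu,\qquad\varepsilon_i\sim\mathcal N(0,\sigma^2I),$$
with $\sigma>0$. Times, locations, and noises are independent. For $T\geqslant1$ and $\lambda\geqslant1$, the risk function is
$$\mathscr R_T(u)=\frac1n\sum_{t_i\leqslant T}|u(t_i,\mathbf X_i)-Y_i|^2+\lambda\int_0^T\|\mathscr F(u)\|_H^2\,dt .$$
The second term is the usual PINN penalty for the constraints $\partial^\alpha\mathscr F(u)=0$, $|\alpha|\leqslant m$. No initial condition is given.

**Definition 2.2** (PINN estimator). A PINN estimator is an admissible function $\hat u_T\in X([0,T])$, computed measurably from the data up to time $T$, whose excess risk
$$\eta=\mathscr R_T(\hat u_T)-\inf_{u\text{ admissible}}\mathscr R_T(u)$$
satisfies $(\mathbb E\eta^2)^{1/2}\leqslant n^{-2}$ for every admissible $u^\star$.

**The class of neural networks.** Let $\phi_\theta$ be a tanh network of width $D$ and fixed depth, with at least two hidden layers. Set
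$$u_\theta(t,x)=\Pi\,\phi_\theta(t,\cos x_1,\sin x_1,\dots,\cos x_d,\sin x_d).$$
Replace the physical penalty by its Monte Carlo estimate at $n_r$ uniform collocation points. Minimize the resulting empirical risk over the admissible $u_\theta$ with $\|\theta\|_2\leqslant D$.

**Proposition 2.3** (Neural networks provide PINN estimators). *For all $n$, $T$, and $\lambda$, this minimizer satisfies Definition 2.2 when $D$, and then $n_r$, are large enough.*

## 3 PINNs can extrapolate

The property required of the sensors is a stability estimate whose constant does not depend on the horizon.

**Definition 3.1** (Observing law). The law $\mu$ is *observing* if there is $C_0\geqslant1$ such that, on every interval $J=[s,t]$,
$$\|w\|_{X(J)}^2+\sup_J\|w\|_V^2\leqslant C_0\Big(\|w(s)\|_V^2+\int_J\big(\|w\|_\mu^2+\varrho^2\big)\Big)\tag{1}$$
in both of the following cases:

- (a) $w=u-v$ with $u,v$ admissible, and $\varrho^2=\|\mathscr F(u)\|_H^2+\|\mathscr F(v)\|_H^2$;
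- (b) $w\in X(J)$ is arbitrary, and $\varrho=\|L_vw\|_H$ for an admissible $v$ with $\mathscr F(v)=0$.

**Proposition 3.2** (Local sensors are observing). *Assume that no nonzero real analytic function on $\mathbb T$ vanishes $\mu_0$-almost everywhere. Then every law in some weak neighborhood of $\mu_0$ is observing.*

The uniform law on any ball, however small, is thus observing. So is a sufficiently fine *finite* array of fixed sensors inside that ball. From now on, $\mu$ is an observing law.

**Theorem 3.3** (Strong convergence, uniformly in time). *There are constants $C,c>0$, depending only on the PDE, $M$, $\mu$, $\sigma$, and $\lambda$, with the following property. For every admissible $u^\star$, every PINN estimator, all $n,T\geqslant1$, and all $t\in[0,T]$,*
$$\Big(\mathbb E\|\hat u_T(t)-u^\star(t)\|_V^4\Big)^{1/2}\leqslant C\Big(\frac1n+\delta(u^\star)^2+e^{-ct}\Big).$$

The norm of $V$ controls the supremum of the error over the whole torus. The term $e^{-ct}$ accounts for the unknown initial state, and is at most $1/n$ once $t\geqslant c^{-1}\log n$. From then on the rate is parametric, with no logarithmic factor. The nonlinearity need not be small, and the solution need not be stable.

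The dependence on the modeling error cannot be improved. Suppose that $\Pi$ is the identity or the Leray projector, and that the support of $\mu$ is not the whole torus. Add to a solution $\delta$ times a bump function in $V$ supported away from the sensors. The data are unchanged, and the modeling error is $O(\delta)$.

## 4 Exact risk of PINNs for nonlinear PDE systems

We now consider a system in a statistically stationary regime. Let $\mathcal K\subset V$ be the set of initial states whose solution satisfies $\|u(t)\|_V\leqslant M-1$ for all $t\geqslant0$. Let $\nu$ be an ergodic invariant probability measure of the PDE on $\mathcal K$. Such measures exist whenever $\mathcal K$ is not empty. In Sections 4 and 5, $u^\star$ is the exact solution with $u^\star(0)\sim\nu$, and expectations include this draw. The PINN does not know $\nu$.

Let $\Phi_t:V\to V$ be the solution operator of $L_{u^\star}w=0$, with singular values $s_1(\Phi_t)\geqslant s_2(\Phi_t)\geqslant\cdots$. The Lyapunov exponents
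$$\chi_i=\lim_{t\to\infty} t^{-1}\log s_i(\Phi_t)$$
exist almost surely, are deterministic, and tend to $-\infty$ with $i$. Set
$$\Lambda=\sum_i\max(\chi_i,0).$$

The forecasting risk and the reconstruction risk are
$$\mathscr E_{n,T}=\frac1T\int_1^T\mathbb E\|\hat u_t(t)-u^\star(t)\|_\mu^2\,dt,\qquad \mathscr I_{n,T}=\frac1T\int_0^T\mathbb E\|\hat u_T(t)-u^\star(t)\|_\mu^2\,dt .$$
In all iterated limits below, each inner limit may be read as an upper or a lower limit.

**Theorem 4.1** (Exact risk of PINNs). *One has*
$$\lim_{\lambda\to\infty}\lim_{n\to\infty}\lim_{T\to\infty}n\,\mathscr E_{n,T}=2\sigma^2\Lambda
\qquad\text{and}\qquad
\lim_{\lambda\to\infty}\lim_{n\to\infty}\lim_{T\to\infty}n\,\mathscr I_{n,T}=0 .$$

A regression with $p$ parameters and $n$ observations has risk about $\sigma^2p/n$. For forecasting, the physics thus reduces an unknown function of space and time to $2\Lambda$ parameters per unit time. This number does not depend on the position of the sensors. For reconstruction the constant vanishes, because unstable errors are revealed by later data and stable errors are ruled out by earlier data.

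The next result concerns extrapolation beyond the last measurement.

**Corollary 4.2** (Forecast horizon). *Fix $\lambda$, let $T_n/\log n\to\infty$, and let $a>0$ satisfy $2a\chi_1<1$. Let $\tilde u$ solve the PDE with $\tilde u(T_n)=\hat u_{T_n}(T_n)$. Then $\tilde u$ exists on $[T_n,T_n+a\log n]$ with probability tending to one, and the supremum of $\|\tilde u-u^\star\|_V$ over this interval tends to zero in probability.*

**Practical considerations.** The number $\Lambda$ can be estimated by simulating the model, before any data are collected. For the two-dimensional Navier–Stokes equations it is bounded by a power of the Reynolds number (Lieb, 1984). The position of the sensors affects the constant in Theorem 3.3, and the values of $n$ and $\lambda$ at which the asymptotic regime begins. Our proof of Proposition 3.2 uses compactness and does not quantify this dependence.

## 5 Optimality of PINNs

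A *forecaster* is any family $(\tilde u_t)$ of elements of $L^2(\mu)$, where $\tilde u_t$ is computed from the data up to time $t$.

### 5.1 The imperfect modeling case

Let $\kappa\in[0,1]$. Denote by $\mathcal U_t$ the set of admissible functions $v$ on $[0,t]$ such that
$$\sup_{s\leqslant t}\|v(s)-u^\star(s)\|_V\leqslant n^{-1/3}\qquad\text{and}\qquad\delta(v)\leqslant\kappa n^{-1/2}.$$
Write $\mathbb E_v$ for the expectation when the data are generated by $v$, and $\mathbb E_\nu$ for the (outer) expectation over $u^\star$. The local worst-case risk is
$$\mathscr E^\kappa_{n,T}(\tilde u)=\frac1T\int_1^T\mathbb E_\nu\Big[\sup_{v\in\mathcal U_t}\mathbb E_v\|\tilde u_t-v(t)\|_\mu^2\Big]dt .$$

**Theorem 5.1** (PINNs are asymptotically minimax).

*(i) For every $\kappa\in(0,1]$,*
$$\liminf_{n\to\infty}\liminf_{T\to\infty}\ \inf_{\tilde u}\ n\,\mathscr E^\kappa_{n,T}(\tilde u)\geqslant2\sigma^2\Lambda .$$
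*This holds even for forecasters that know the reference solution $u^\star$.*

*(ii) The PINN forecaster $\tilde u_t=\hat u_t(t)$ satisfies*
$$\lim_{\lambda\to\infty}\lim_{\kappa\to0}\lim_{n\to\infty}\lim_{T\to\infty}n\,\mathscr E^\kappa_{n,T}(\tilde u)=2\sigma^2\Lambda .$$

A modeling error that is an arbitrarily small multiple of $n^{-1/2}$ is therefore enough to prevent any improvement on the constant of Theorem 4.1.

### 5.2 The perfect modeling case

Suppose now that the model is exact and that $\nu$ is known. The best forecaster is the posterior mean, with risk
$$\mathscr E^{\rm oracle}_{n,T}=\inf_{\tilde u}\frac1T\int_1^T\mathbb E\|\tilde u_t-u^\star(t)\|_\mu^2\,dt .$$
Let $h$ be the Kolmogorov–Sinai entropy of the time-one map of the PDE under $\nu$.

**Theorem 5.2** (Entropy determines the oracle risk). *One has*
$$\lim_{n\to\infty}\lim_{T\to\infty}n\,\mathscr E^{\rm oracle}_{n,T}=2\sigma^2h .$$
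*In particular, the PINN attains the constant of the oracle if and only if $h=\Lambda$.*

Theorems 4.1 and 5.2 together recover Ruelle's inequality $h\leqslant\Lambda$. The equality $h=\Lambda$ is Pesin's formula. It characterizes the Sinai–Ruelle–Bowen measures, which are the standard description of physically observable regimes (Ledrappier and Young, 1985; see Blumenthal and Young, 2017, for Banach spaces, under additional hypotheses). When it holds, knowing the statistics of the flow adds nothing, at first order, to knowing the equation. The inequality can also be strict: at an unstable equilibrium, $h=0<\Lambda$.

## 6 Conclusion

For nonlinear parabolic systems, a PINN turns local noisy measurements into an estimate on the whole domain, at the parametric rate and for arbitrarily long times. Its forecasting risk is given by the positive Lyapunov exponents and is asymptotically minimax.

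These results concern approximate global minimizers, and we make no claim about gradient descent. Natural next steps are to quantify the constant $C_0$, and to treat domains with boundaries and equations without parabolic smoothing.

## A Notation and reminders

The constants $C,c>0$ and $\vartheta\in(0,1)$ may change from line to line. They may depend on the PDE, $M$, $\mu$, $\sigma$, and $\lambda$, but not on $n$, $T$, $t$, or the solution. Further dependence is shown by subscripts. The constant $C_0$ of (1) does not depend on $\lambda$.

**Linear parabolic equations.** For admissible $u,v$, let
$$L_{u,v}=\partial_t+A-\int_0^1\mathcal P'(v+a(u-v))\,da .$$
Then $\mathscr F(u)-\mathscr F(v)=L_{u,v}(u-v)$ and $L_{v,v}=L_v$. The Cauchy problem for $L_{u,v}$ is well posed in $X(J)$. Testing the equation with $Aw$ gives, for $J=[s,t]$ of length at most one,
$$\|w\|_{X(J)}^2+\sup_J\|w\|_V^2\leqslant C\Big(\|w(s)\|_V^2+\int_J\|L_{u,v}w\|_H^2\Big).\tag{2}$$
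If $|J|\geqslant1$, then $\sup_J\|w\|_V\leqslant C\|w\|_{X(J)}$.

Since $\|A^ae^{-tA}\|\leqslant C_at^{-a}$, Duhamel's formula shows that the time-one image of $\mathcal K$ is bounded in $D(A^{3/4})$, which embeds compactly in $V$. Hence $\nu$ has compact support. In the same way, $\Phi_1$ is a compact operator.

**Multiplicative ergodic theorem** (Ruelle, 1982). For a stationary, bounded cocycle of compact operators on a Hilbert space, the exponents $\chi_i$ exist almost surely and tend to $-\infty$. Let $r$ be the number of nonnegative exponents. There are random orthonormal vectors $e_1,\dots,e_r$ such that $t^{-1}\log\|\Phi_te_i\|\to\chi_i$. The norm of $\Phi_t$ on their orthogonal complement decays exponentially.

**Entropy** (Walters, 1982). For a finite Borel partition $\mathcal Q$, let $Z_j$ be the cell containing $u^\star(j)$. Let $h(\mathcal Q)=\lim_T T^{-1}\mathsf H(Z_0,\dots,Z_{T-1})$, where $\mathsf H$ is the Shannon entropy. Then $h=\sup_{\mathcal Q}h(\mathcal Q)$. Moreover, $h(\mathcal Q)\to h$ when the diameters of the cells within the support of $\nu$ tend to zero.

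**Van Trees inequality** (Gill and Levit, 1995). Consider a regular model indexed by $a\in\mathbb R^r$, with constant Fisher information matrix $\mathcal I$. Take a smooth compactly supported prior with finite Fisher information matrix $\mathcal I_0$. Every estimator of $\langle g,a\rangle$ then has Bayes squared error at least $\langle g,(\mathcal I+\mathcal I_0)^{-1}g\rangle$.

## B Some useful lemmas

**Lemma B.1** (Analytic smoothing). *Let $u,v,w\in C((0,1];V)$ be bounded mild solutions of $\mathscr F(u)=\mathscr F(v)=L_{u,v}w=0$. Then $w(1)$ is real analytic.*

*Proof.* We follow the method of Foias and Temam (1989). The triple $z=(u,v,w)$ solves a polynomial system of the same form as the original one. Let $E_s$ be the Fourier multiplier $e^{s|\xi|}$. For small $s$, the coefficients of $P$ have finite norm $\|E_s\cdot\|_{H^m}$, and
$$\|E_s(fg)\|_{H^m}\leqslant C\|E_sf\|_{H^m}\|E_sg\|_{H^m},\qquad\|E_se^{-sA}\|_{V\to V}\leqslant C,\qquad\|E_se^{-sA}\|_{H\to V}\leqslant Cs^{-1/2}.$$
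For $s_1$ small, the Duhamel map started from $z(1-s_1)$ is therefore a contraction on a ball for the norm $\sup_{s\leqslant s_1}\|E_sz(1-s_1+s)\|_V$. By uniqueness of mild solutions, its fixed point is $z$. Thus $E_{s_1}w(1)\in V$, and $w(1)$ is analytic. ∎

For an interval $J$ with $|J|\geqslant1$, define the sampling errors
$$\Xi(f)=\frac1n\sum_{t_i\in J}f(t_i,\mathbf X_i)-\int_J\!\int f\,d\mu\,dt,\qquad \Xi'(w)=\frac1n\sum_{t_i\in J}\langle\varepsilon_i,w(t_i,\mathbf X_i)\rangle .$$

**Lemma B.2** (Sampling errors). *There is a random variable $W(J)$, with $(\mathbb EW(J)^4)^{1/4}\leqslant C|J|n^{-1/2}$, such that for all $w,w'\in X(J)$,*
$$|\Xi'(w)|\leqslant W(J)\|w\|_{X(J)},$$
$$|\Xi(\langle w,w'\rangle)|\leqslant W(J)\Big(\|w\|_{X(J)}\sup_J\|w'\|_V+\|w'\|_{X(J)}\sup_J\|w\|_V\Big).$$

*Proof.* Point evaluations are uniformly bounded on the Hilbert space $H^1(J;H^m)$. Let $W(J)$ be a large constant times the sum of the dual norms of $\Xi$ and $\Xi'$ on this space. The two inequalities follow from Leibniz's rule and the algebra property of $H^m$.

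Split the Poisson process into $n$ independent processes of rate one. Each of $\Xi$ and $\Xi'$ becomes an average of $n$ i.i.d. centered vectors $\zeta_j$ in a Hilbert space, with $\mathbb E\|\zeta_j\|^4\leqslant C|J|^4$. Expanding the fourth power gives $\mathbb E\|\sum_j\zeta_j\|^4\leqslant3n^2\,\mathbb E\|\zeta_1\|^4$. ∎

## C Proofs of Sections 2 and 3

### C.1 Proof of Proposition 2.3

The excess risk is at most the sum of two terms.

The first is twice the supremum, over the network class, of the Monte Carlo error on the penalty. The integrand is continuous and the parameter set is compact. By the uniform law of large numbers, this term tends to zero in $L^2$ as $n_r\to\infty$. It does not involve the data.

The second is the difference between the infima of $\mathscr R_T$ over the network class and over all admissible functions. The images under $\Pi$ of polynomials in $(t,\cos x_j,\sin x_j)$ are dense in $X([0,T])$. Tanh networks with a fixed number of hidden layers, at least two, approximate smooth functions on a cube in every $C^K$ norm (Doumèche et al., 2023, Proposition 2.3). By first multiplying the target by a factor slightly below one, we see that admissible networks are dense among admissible functions. Since $\mathscr R_T$ is continuous, the second term decreases to zero as $D\to\infty$.

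This term is dominated by $\mathscr R_T(0)$, so it tends to zero in $L^4$ when the data are generated by $u^\star=0$. The likelihood ratios of the admissible $u^\star$ with respect to $u^\star=0$ are bounded in $L^2$. By the Cauchy–Schwarz inequality, the term tends to zero in $L^2$ uniformly in $u^\star$. ∎

### C.2 Proof of Proposition 3.2

**Step 1: One unit of time.** We claim that there are $c_0,C>0$ and a weak neighborhood of $\mu_0$ such that
$$\|w(1)\|_V^2\leqslant\tfrac12\|w(0)\|_V^2+C\int_0^1\big(\|w\|_\mu^2+\|L_{u,v}w\|_H^2\big)\tag{3}$$
for all $\mu$ in this neighborhood, all $w\in X([0,1])$, and all admissible $u,v$ whose residuals have norm at most $c_0$ in $L^2(0,1;H)$.

Suppose not. Then there are $\mu_j\to\mu_0$ and functions $u_j,v_j,w_j$ such that

- $\|w_j(1)\|_V=1$ and $\|w_j(0)\|_V^2\leqslant2$;
- $\int_0^1\|w_j\|_{\mu_j}^2\to0$;
- $\mathscr F(u_j)$, $\mathscr F(v_j)$, and $L_{u_j,v_j}w_j$ tend to zero in $L^2(0,1;H)$.

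By (2), $w_j$ is bounded in $L^\infty(0,1;V)$. Each of the three sequences therefore solves $\partial_tz_j+Az_j=g_j+g_j'$, with $z_j(0)$ bounded in $V$, $g_j$ bounded in $L^\infty(0,1;H)$, and $g_j'\to0$ in $L^2(0,1;H)$.

The contribution of $g_j'$ tends to zero in $C([0,1];V)$. The rest of $z_j$ is bounded in $H^1(0,1;H)$, and in $L^\infty(s,1;D(A^{3/4}))$ for each $s>0$. By the Arzelà–Ascoli theorem, a subsequence of $(u_j,v_j,w_j)$ converges in $C([s,1];V)$ for every $s>0$.

The limit $(u,v,w)$ satisfies the assumptions of Lemma B.1, and $\|w(1)\|_V=1$. Uniform convergence of $w_j$ and weak convergence of $\mu_j$ give $\int_{1/2}^1\|w\|_{\mu_0}^2=0$. By continuity in time, the analytic function $w(1)$ vanishes $\mu_0$-almost everywhere. Hence $w(1)=0$, a contradiction.

**Step 2: Iteration.** Cut $J=[s,t]$ at the times $s+j$. Let $a_j=\|w(s+j)\|_V^2$, and let $b_j$ be the integral of $\|w\|_\mu^2+\varrho^2$ over the piece that starts at $s+j$. In both cases of Definition 3.1, each piece of length one satisfies
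$$a_{j+1}\leqslant\tfrac12a_j+Cb_j .$$
This follows from (3), except in case (a) when one of the residuals exceeds $c_0$. But then $a_{j+1}\leqslant4M^2\leqslant4M^2c_0^{-2}b_j$.

Summing gives $\sum_ja_j\leqslant2a_0+C\sum_jb_j$. Applying (2) on each piece yields (1). ∎

### C.3 Proof of Theorem 3.3

Write $\hat u=\hat u_T$, $e=\hat u-u^\star$, and $\delta=\delta(u^\star)$. Fix $t$. For integers $r\geqslant1$, set
$$J_r=[t-r,t+r]\cap[0,T],\qquad S_r=\|e\|_{X(J_r)}^2,\qquad\zeta_r(s)=\min\big(1,(|s-t|-r)_+\big).$$

**Step 1: A competitor.** The function $\tilde u=u^\star+\zeta_re$ is admissible by convexity. It equals $u^\star$ on $J_r$ and $\hat u$ outside $J_{r+1}$. We expand the inequality $\mathscr R_T(\hat u)\leqslant\mathscr R_T(\tilde u)+\eta$ and apply Lemma B.2 to $e$ and $\zeta_re$, which are bounded by $2M$ in $V$. With $W_{r+1}=W(J_{r+1})$, this gives
$$\int_{J_{r+1}}\big(\|e\|_\mu^2+\lambda\|\mathscr F(\hat u)\|_H^2\big)\leqslant\int_{J_{r+1}}\big(\|\zeta_re\|_\mu^2+\lambda\|\mathscr F(\tilde u)\|_H^2\big)+CW_{r+1}S_{r+1}^{1/2}+\eta .$$
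Since $\mathscr F(\tilde u)=\mathscr F(u^\star)+L_{\tilde u,u^\star}(\zeta_re)$, the integral on the right is at most $Cr\delta^2+C(S_{r+1}-S_r)$.

**Step 2: Stability.** Apply (1), case (a), on $J_r$. If $t\geqslant r+1$, the initial term satisfies
$$\|e(t-r)\|_V^2\leqslant C\|e\|^2_{X([t-r-1,t-r])}\leqslant C(S_{r+1}-S_r).$$
Otherwise it is at most $4M^2$. Together with Step 1,
$$S_r\leqslant C(S_{r+1}-S_r)+C\big(W_{r+1}S_{r+1}^{1/2}+r\delta^2+\eta+\mathbf 1_{r+1>t}\big).$$

**Step 3: Iteration.** We have $CW_{r+1}S_{r+1}^{1/2}\leqslant\frac12S_r+\frac12(S_{r+1}-S_r)+C'W_{r+1}^2$. Rearranging gives
$$S_r\leqslant\vartheta S_{r+1}+C\big(W_{r+1}^2+r\delta^2+\eta+\mathbf 1_{r+1>t}\big).$$
The sequence $(S_r)$ is eventually constant. Therefore
$$S_1\leqslant C\sum_{r\geqslant1}\vartheta^{r}\big(W_{r+1}^2+r\delta^2+\eta+\mathbf 1_{r+1>t}\big).$$
By Minkowski's inequality and Lemma B.2,
$$\big(\mathbb E\|e\|_{X(J_1)}^4\big)^{1/2}\leqslant C\big(n^{-1}+\delta^2+e^{-ct}\big).\tag{4}$$
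Since $\|e(t)\|_V\leqslant C\|e\|_{X(J_1)}$, the theorem follows. ∎

## D Proofs of Section 4

Write $L=L_{u^\star}$. In this section, $x$ stands for a point of $\mathbb T$ together with a component index, and integration against $\mu(dx)$ includes the sum over components. We keep the notation $J_r$ and $\zeta_r$ of Section C.3.

### D.1 Reduction to a linear problem

On $X([0,T])$, consider the inner product
$$Q(w,w')=\lambda\langle w(0),w'(0)\rangle_V+\int_0^T\big(\lambda\langle Lw,Lw'\rangle_H+\langle w,w'\rangle_\mu\big).$$
By (1), case (b), it is equivalent to the inner product of $X([0,T])$, uniformly in $T\geqslant1$. Let $\varphi_{t,x}$ represent evaluation at $(t,x)$, so that $Q(\varphi_{t,x},w)=w(t,x)$ for all $w$. Set
$$\Sigma_T(t)=\int\!\int_0^T\|\varphi_{t,x}(s)\|_\mu^2\,ds\,\mu(dx).$$
Both $\|\varphi_{t,x}\|_{X([0,T])}$ and $\Sigma_T(t)$ are at most $C$.

**Lemma D.1** (Exponential forgetting). *One has $\|\varphi_{t,x}\|_{X([0,T]\setminus J_r)}\leqslant C\vartheta^r$.*

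*Proof.* Write $\varphi=\varphi_{t,x}$ and $U_r=\|\varphi\|^2_{X([0,T]\setminus J_r)}$. The function $\varphi$ minimizes $Q(w,w)-2w(t,x)$, and $(1-\zeta_r)\varphi$ takes the same value at $(t,x)$. Comparing the two, the part of $Q(\varphi,\varphi)$ located outside $J_{r+1}$ is at most $C(U_r-U_{r+1})$. This part includes the initial term when $0\notin J_{r+1}$.

Apply (1) on $[0,t-r-1]$ and on $[t+r+1,T]$, whenever these intervals have positive length. For the second one, $\|\varphi(t+r+1)\|_V^2\leqslant C(U_r-U_{r+1})$. We obtain $U_{r+1}\leqslant C(U_r-U_{r+1})$, so $U_r$ decays geometrically. ∎

**Lemma D.2** (Linearization, uniformly in time). *Let $\gamma>0$ and $\kappa\in[0,1]$. For $n\geqslant n_0(\gamma)$, for $t_0(n,\gamma)\leqslant t\leqslant T$, and for all $u^\star(0)\in\mathcal K$ and $v\in\mathcal U_T$,*
$$\Big|\big(n\,\mathbb E_v\|\hat u_T(t)-v(t)\|_\mu^2\big)^{1/2}-\sigma\,\Sigma_T(t)^{1/2}\Big|\leqslant\gamma+C\kappa .$$

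*Proof.* Write $\hat u=\hat u_T$, $e=\hat u-v$, $\delta=\delta(v)$, and $\varphi=\varphi_{t,x}$. Fix an integer $R$, and set
$$\psi=(1-\zeta_R)\varphi,\qquad J=J_{R+1},\qquad \xi=\|e\|_{X(J)},\qquad W=W(J).$$
Take $t$ large enough, depending on $n$ and $R$. Then $\psi(0)=0$. By (4) and Lemma B.2, the $L^4$ norms of $\xi$ and $W$ are at most $C_Rn^{-1/2}$.

**Step 1: First-order condition.** We claim that, for $n$ large,
$$|Q(e,\psi)-\Xi'(\psi)|\leqslant C\delta+C_R\Big(n\eta+\frac{1+W}n+(\xi+\delta)(\xi+W+n^{-1/3})\Big).\tag{5}$$
The left side is always at most $C(\xi+W)$. So (5) holds when $\xi$ exceeds a small fixed constant, and we may assume that $\xi$ is below this constant.

Since $\|v\|_V\leqslant M-1/2$, the functions $\hat u+a\psi$ with $a=\pm1/n$ are then admissible. In $L^2(J;H)$,
$$\mathscr F(\hat u)=\mathscr F(v)+Le+O\big(\xi(\xi+n^{-1/3})\big),\qquad L_{\hat u}\psi=L\psi+O(\xi+n^{-1/3}).$$
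With Lemma B.2, it follows that
$$\mathscr R_T(\hat u+a\psi)-\mathscr R_T(\hat u)=2a\Big[Q(e,\psi)-\Xi'(\psi)+\lambda\int_J\langle\mathscr F(v),L\psi\rangle_H\Big]+\rho,$$
where
$$|\rho|\leqslant C_R\big(|a|(\xi+\delta)(\xi+W+n^{-1/3})+a^2(1+W)\big).$$
The left side is at least $-\eta$ for both signs of $a$. By Lemma D.1, $|\int_J\langle\mathscr F(v),L\psi\rangle_H|\leqslant C\delta$, with $C$ independent of $R$. This proves (5). The right side of (5) has $L^2$ norm at most $C\kappa n^{-1/2}+C_Rn^{-5/6}$.

**Step 2: Removing the cutoff.** Take $\Xi'$ on the whole interval $[0,T]$. Since $e(t,x)=Q(e,\varphi)$,
$$e(t,x)-\Xi'(\varphi)=\big[Q(e,\psi)-\Xi'(\psi)\big]+Q(e,\zeta_R\varphi)-\Xi'(\zeta_R\varphi).$$
Cover $[0,T]$ by unit intervals. By (4) and Lemma D.1, the $L^2$ norm of $Q(e,\zeta_R\varphi)$ is at most
$$C\sum_{j\geqslant R}\vartheta^j\big(n^{-1/2}+e^{-c(t-j)_+}\big)\leqslant C\vartheta^Rn^{-1/2}+Ce^{-c't}.$$
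For every deterministic $w$, one has $\mathbb E\,\Xi'(w)^2=\sigma^2n^{-1}\int_0^T\|w\|_\mu^2$. So $\Xi'(\zeta_R\varphi)$ has $L^2$ norm at most $C\vartheta^Rn^{-1/2}$.

**Step 3: Conclusion.** Uniformly in $x$, the $L^2$ norm of $\sqrt n\,(e(t,x)-\Xi'(\varphi_{t,x}))$ is at most
$$C\kappa+C\vartheta^R+C_Rn^{-1/3}+C\sqrt n\,e^{-c't}.$$
Moreover, $n\int\mathbb E\,\Xi'(\varphi_{t,x})^2\mu(dx)=\sigma^2\Sigma_T(t)$. Use the triangle inequality in $L^2(\mathbb P\otimes\mu)$, and choose $R$, then $n$, then $t$ large. ∎

### D.2 A determinant formula

Identify $w\in X([0,T])$ with the pair $(w(0),Lw)$ in $\mathcal H=V\times L^2(0,T;H)$. Point evaluations are bounded, so the maps $O_t:\mathcal H\to L^2(\mu)$, $O_tw=w(t)$, are Hilbert–Schmidt, uniformly in $t\leqslant T$. Set
$$K_t=\int_0^tO_s^*O_s\,ds,\qquad \mathcal D_\lambda(T)=\log\det(I+K_T/\lambda).$$
Let $G_t$ be the compression of $K_t$ to $V\times\{0\}$. Thus $\langle G_ta,a\rangle=\int_0^t\|\Phi_sa\|_\mu^2\,ds$.

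Let $B$ be a positive, bounded, invertible operator on $\mathcal H$. Jacobi's formula for the derivative of a determinant gives
$$\log\det\big(I+B^{-1/2}K_TB^{-1/2}\big)=\int_0^T\operatorname{tr}\big(O_t(B+K_t)^{-1}O_t^*\big)dt=\int_0^T\!\!\int\sup_{w}\frac{w(t,x)^2}{\langle(B+K_t)w,w\rangle}\,\mu(dx)\,dt .\tag{6}$$
The same formula holds for compressions to any closed subspace of $\mathcal H$.

By (1), $\Phi_T^*\Phi_T\leqslant C_0(I+G_T)$. Let $b\geqslant1$, and let $E\subset V$ be a closed subspace containing the first $r$ right singular vectors of $\Phi_T$. The min–max principle gives, for the compression of $G_T$ to $E$,
$$\log\det\big(I+G_T|_E/b\big)\geqslant2\sum_{i\leqslant r}\log^+s_i(\Phi_T)-r\log(C_0b).\tag{7}$$

**Lemma D.3** (Growth of the determinant). *For every $\lambda\geqslant1$, $\liminf_T\mathbb E\mathcal D_\lambda(T)/T\geqslant2\Lambda$. Moreover, $\limsup_{\lambda\to\infty}\limsup_T\mathbb E\mathcal D_\lambda(T)/T\leqslant2\Lambda$.*

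*Proof.* We have $\mathcal D_\lambda(T)\geqslant\log\det(I+G_T/\lambda)$. The first statement follows from (7) and Fatou's lemma, with $r$ the number of positive exponents. We prove the second in two steps.

**Step 1: Exact solutions of the linearized equation.** Let $e_1,\dots,e_r$ be given by the multiplicative ergodic theorem, and let $S$ be their orthogonal complement. Hadamard's inequality gives
$$\log\det(I+C_0G_T)\leqslant\sum_{i\leqslant r}\log\big(1+C_0\langle G_Te_i,e_i\rangle\big)+C_0\operatorname{tr}(G_T|_S).$$
The sum is at most $2\Lambda T+o(T)$. The embedding $V\to L^2(\mu)$ is Hilbert–Schmidt, so the trace is at most $C\int_0^\infty\|\Phi_t|_S\|^2dt$, which is almost surely finite.

By (6) and (1), the left side is also at most $CT$, deterministically. Fatou's lemma therefore yields
$$\limsup_{T\to\infty}T^{-1}\,\mathbb E\log\det(I+C_0G_T)\leqslant2\Lambda.\tag{8}$$

**Step 2: Restarting.** Let $s\leqslant t$. Since $\lambda\geqslant1$, inequality (1) on $[0,s]$ shows that
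$$\langle(\lambda+K_t)w,w\rangle\geqslant C_0^{-1}\|w(s)\|_V^2+\lambda\int_s^T\|Lw\|_H^2+\int_s^t\|w\|_\mu^2 .$$
Fix $\tau\geqslant1$, and consider the last expression in (6) with $B=\lambda I$. The contribution of the times $t\in[s,s+\tau]$ is at most the same expression for the problem started at time $s$, with horizon $\tau$ and $B=\operatorname{diag}(C_0^{-1},\lambda)$.

By stationarity, the latter has the law of
$$\log\det\big(I+C_0R_0R_0^*+\lambda^{-1}R_1R_1^*\big).$$
Here $R_0$ and $R_1$ map the initial value and the source term, respectively, to the solution in $L^2([0,\tau]\times\mathbb T,dt\otimes\mu)$. We have $R_0^*R_0=G_\tau$ and $\operatorname{tr}(R_1R_1^*)\leqslant c_\tau$, where $c_\tau$ does not depend on $\lambda$. The log-determinant is thus at most $\log\det(I+C_0G_\tau)+c_\tau/\lambda$.

Summing over consecutive windows, and using that $\mathcal D_\lambda(T)$ is nondecreasing in $T$, we get
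$$\limsup_{T\to\infty}\frac{\mathbb E\mathcal D_\lambda(T)}T\leqslant\frac{\mathbb E\log\det(I+C_0G_\tau)}\tau+\frac{c_\tau}{\lambda\tau}.$$
Let $\lambda\to\infty$, then $\tau\to\infty$, and apply (8). ∎

### D.3 Proof of Theorem 4.1

Let $B_t=\lambda+K_t$. The form $Q$ is represented on $\mathcal H$ by $B_T$, so
$$\Sigma_T(t)=\operatorname{tr}\big(O_tB_T^{-1}K_TB_T^{-1}O_t^*\big).$$
Neither $O_t$ nor $K_t$ involves the source term after time $t$. Hence $\Sigma_t(t)$ can be computed in the same space $\mathcal H$, and
$$\Sigma_t(t)=\operatorname{tr}\big(O_tB_t^{-1}O_t^*\big)-\lambda\operatorname{tr}\big(O_tB_t^{-2}O_t^*\big).$$
For $t<1$ we take this bounded quantity as the definition.

The last term is the derivative of the effective dimension
$$\mathcal N_\lambda(t)=\operatorname{tr}(K_tB_t^{-1})=\operatorname{tr}(I-\lambda B_t^{-1}).$$
With (6), we obtain
$$\int_0^T\Sigma_t(t)\,dt=\mathcal D_\lambda(T)-\mathcal N_\lambda(T),\qquad\int_0^T\Sigma_T(t)\,dt=\operatorname{tr}\big((K_TB_T^{-1})^2\big)\leqslant\mathcal N_\lambda(T).\tag{9}$$

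For $y\geqslant0$, one has $y/(1+y)\leqslant2\log(1+y)-2\log(1+y/2)$. Therefore
$$0\leqslant\mathcal N_\lambda(T)\leqslant2\big(\mathcal D_\lambda(T)-\mathcal D_{2\lambda}(T)\big).$$
By Lemma D.3, $\mathbb E\mathcal D_\lambda(T)/T\to2\Lambda$ and $\mathbb E\mathcal N_\lambda(T)/T\to0$ as $T\to\infty$ and then $\lambda\to\infty$.

Finally, fix $\lambda$ and apply Lemma D.2 with $v=u^\star$ and $\kappa=0$. The times $t\leqslant t_0(n,\gamma)$ do not contribute as $T\to\infty$, because the errors are bounded. Since $\Sigma_T(t)\leqslant C$, both differences
$$n\,\mathscr E_{n,T}-\frac{\sigma^2}T\,\mathbb E\int_0^T\Sigma_t(t)\,dt\qquad\text{and}\qquad n\,\mathscr I_{n,T}-\frac{\sigma^2}T\,\mathbb E\int_0^T\Sigma_T(t)\,dt$$
tend to zero as $T\to\infty$ and then $n\to\infty$. The theorem follows from (9). ∎

### D.4 Proof of Corollary 4.2

Choose $\gamma>\max(\chi_1,0)$ with $2a\gamma<1$, and fix $\tau\geqslant1$. Since $\mathcal P$ is a polynomial, (2) gives $r_\tau>0$ with the following property. Let a solution start at distance $r\leqslant r_\tau$ from a point $z\in\mathcal K$. It then exists up to time $\tau$ and stays within $C_\tau r$ of the solution from $z$. At time $\tau$, it is within $(1+\|\Phi_\tau(z)\|)r$ of that solution.

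As $\tau\to\infty$, the variable $\tau^{-1}\log(1+\|\Phi_\tau\|)$ tends to $\max(\chi_1,0)$ in $L^1(\nu)$. By stationarity and Markov's inequality, its average over any given number of consecutive windows exceeds $\gamma$ with probability at most $p_\tau$, where $p_\tau\to0$.

Outside this event, the product of the amplification factors over $[T_n,T_n+a\log n]$ is at most $C_\tau n^{a\gamma}$. Each factor is at least one, so the partial products obey the same bound. By Theorem 3.3, the initial error is $O_{\mathbb P}(n^{-1/2})$. Since $a\gamma<1/2$, induction over the windows shows that the error stays below $r_\tau$ and tends to zero, up to an event of probability $p_\tau+o(1)$. Let $\tau\to\infty$. ∎

## E Proofs of Section 5

### E.1 Proof of Theorem 5.1

Lemma D.2 is uniform over $v\in\mathcal U_t$, so statement (ii) follows as in Section D.3.

For (i), we may assume that the number $r$ of positive exponents is at least one. Fix $\tau\geqslant1$, and consider a window $[s,s+\tau]$ with $s\geqslant1$. We condition on $u^\star$, and let $\Phi$ and $G$ refer to the linearized equation started at time $s$. Let $E$ be the span of the first $r$ right singular vectors of $\Phi_\tau$. For $a\in E$, define
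$$w_a(t)=\begin{cases}0&\text{if }t\leqslant s-1,\\(t-s+1)\,e^{-(s-t)A}a&\text{if }s-1\leqslant t\leqslant s,\\\Phi_{t-s}\,a&\text{if }s\leqslant t\leqslant s+\tau,\end{cases}$$
and let $v_a=u^\star+n^{-1/2}w_a$.

We have $\|w_a\|_{X([s-1,s])}\leqslant C\|a\|_V$, and $Lw_a=0$ after time $s$. Hence
$$\delta(v_a)\leqslant C\|a\|_V\,n^{-1/2}+C_\tau n^{-1}\qquad\text{for }\|a\|_V\leqslant1 .$$
If $\|a\|_V\leqslant c\kappa$ and $n$ is large enough, depending on $\tau$ and $\kappa$, then $v_a\in\mathcal U_t$ for every $t$ in the window.

Put on the ball $\|a\|_V\leqslant c\kappa$ a fixed smooth radial prior with finite Fisher information. The data up to time $t$ form a Gaussian linear model in $a$. Its Fisher information is the quadratic form $\sigma^{-2}\int_0^t\|w_a\|_\mu^2$. The sum of the two information matrices is at most $\sigma^{-2}(b+G_{t-s}|_E)$, where $b\geqslant1$ depends on $\kappa$ and $r$, but not on $\tau$ or $n$.

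Apply the van Trees inequality to each linear functional $a\mapsto w_a(t,x)$. Integrate over $x$ and $t$, and use (6) and (7). For every forecaster,
$$n\int_s^{s+\tau}\sup_{v\in\mathcal U_t}\mathbb E_v\|\tilde u_t-v(t)\|_\mu^2\,dt\geqslant\sigma^2\log\det\big(I+G_\tau|_E/b\big)\geqslant2\sigma^2\sum_{i\leqslant r}\log^+s_i(\Phi_\tau)-\sigma^2r\log(C_0b).$$
By stationarity, the expectation of the right side does not depend on $s$. Sum over consecutive windows, and let $T$, then $n$, then $\tau$ tend to infinity. Fatou's lemma gives the bound $2\sigma^2\Lambda$. ∎

### E.2 Proof of Theorem 5.2

Let $\mathsf I_T$ be the mutual information between $u^\star$ and the data up to time $T$. In this proof, $\hat u$ is a PINN estimator with $\lambda=1$.

**Step 1: Risk and information.** Let $U$ be a bounded random vector, $\bar U=U-\mathbb EU$, and $m_2=\mathbb E|\bar U|^2$. If $\varepsilon\sim\mathcal N(0,\sigma^2I)$ is independent of $U$, then
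$$\mathsf I(U;U+\varepsilon)=\frac{m_2}{2\sigma^2}-\mathrm{KL}\big(\mathrm{law}(\bar U+\varepsilon)\,\big\|\,\mathrm{law}(\varepsilon)\big).$$
The Kullback–Leibler divergence is at most the $\chi^2$ divergence. With $\bar U'$ an independent copy of $\bar U$, the latter equals $\mathbb E\exp(\langle\bar U,\bar U'\rangle/\sigma^2)-1$. Since $\bar U$ is bounded and centered, this is at most $Cm_2^2$.

Let $m_2(t,x)$ and $\iota(t,x)$ be the values of $m_2$ and $\mathsf I(U;U+\varepsilon)$ when $U$ follows the posterior law of $u^\star(t,x)$, given the data before time $t$. The chain rule and the compensation formula for Poisson processes give
$$\mathsf I_T=\mathbb E\sum_{t_i\leqslant T}\iota(t_i,\mathbf X_i)=n\int_0^T\!\!\int\mathbb E\,\iota(t,x)\,\mu(dx)\,dt .$$
On the other hand,
$$T\,\mathscr E^{\rm oracle}_{n,T}=\int_1^T\!\!\int\mathbb E\,m_2(t,x)\,\mu(dx)\,dt .$$
The posterior variance is at most the conditional squared error of $\hat u_t(t,x)$. By Jensen's inequality and Theorem 3.3, $\mathbb E\,m_2(t,x)^2\leqslant C(n^{-2}+e^{-ct})$. Therefore
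$$\Big|\frac{\mathsf I_T}T-\frac{n\,\mathscr E^{\rm oracle}_{n,T}}{2\sigma^2}\Big|\leqslant\frac Cn+\frac{Cn}T.\tag{10}$$
Since $\mathsf I_T$ is nondecreasing, it is enough to study $\mathsf I_T/T$ for integer $T$.

**Step 2: Upper bound on the information.** Let $\mathcal Q$ be a finite partition of the compact support of $\nu$ into sets of diameter at most $\gamma$. Let $Z=(Z_0,\dots,Z_{T-1})$ be as in Appendix A.

By (2), two solutions with the same $Z$ stay within $C\gamma$ of each other on $[0,T]$. The Kullback–Leibler divergence between the laws of their data is thus at most $CnT\gamma^2$. By convexity of the divergence and the chain rule,
$$\mathsf I_T\leqslant\mathsf H(Z)+CnT\gamma^2 .$$
Letting $T\to\infty$ and then $\gamma\to0$ shows that $\limsup_T\mathsf I_T/T\leqslant h$ for every $n$.

**Step 3: Lower bound on the information.** Let $\mathcal Q$ be a finite Borel partition of $V$ whose cells have $\nu$-null boundaries. Guess $Z_j$ by the cell containing $\hat u_T(j)$. Let $\beta(\gamma)$ be the $\nu$-measure of the set of points within distance $\gamma$ of a boundary, so that $\beta(\gamma)\to0$ as $\gamma\to0$. By Theorem 3.3, the guess is wrong with probability
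$$p_j\leqslant\beta(\gamma)+C\gamma^{-2}\big(n^{-1}+e^{-cj}\big).$$
Let $\mathsf H_2$ be the binary entropy function. The data processing inequality and Fano's inequality give
$$\mathsf I_T\geqslant\mathsf H(Z)-\sum_{j<T}\big(\mathsf H_2(p_j)+p_j\log|\mathcal Q|\big).$$
Let $T\to\infty$, then $n\to\infty$, then $\gamma\to0$. We obtain
$$\liminf_{n\to\infty}\liminf_{T\to\infty}\mathsf I_T/T\geqslant h(\mathcal Q).$$

Covering the support of $\nu$ by finitely many small balls with $\nu$-null spheres produces such partitions, with arbitrarily small cells within the support. The right side can therefore be replaced by $h$. Together with Step 2 and (10), this proves the theorem. ∎
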